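# Algebraic points are dense in the boundary of the Barnsley–Harrington Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the set of zeros in the unit disk of power series with constant term $1$ and all other coefficients in a finite real alphabet. We prove that every non-real boundary point of $M$ is a limit of boundary points at which exactly one of these series vanishes, that series being eventually periodic. For the alphabet $\{-1,0,1\}$ this proves the conjecture of Calegari, Koch and Walker that algebraic points are dense in the boundary of the Barnsley–Harrington Mandelbrot set. For the alphabets $\{-h,\dots,h\}$ we also prove that the boundary has Hausdorff dimension strictly between $1$ and $2$, both globally and near each of its non-real points.

## 1. Introduction

Let $A\subset\mathbb R$ be a finite set with at least two elements, and let $\mathbb D$ be the open unit disk. Put
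$$
\mathcal F=\Big\{f=1+\sum_{k\ge1}f_kz^k:\ f_k\in A\Big\},\qquad Z(\lambda)=\{f\in\mathcal F:f(\lambda)=0\},
$$
$$
M_A=\{\lambda\in\mathbb D: Z(\lambda)\neq\emptyset\}.
$$
The set $M_A$ is closed in $\mathbb D$, and boundaries are taken in $\mathbb D$. We write $M_h$ when $A=\{-h,\dots,h\}$.

The set $M_1$ is the Mandelbrot set for pairs of linear maps of Barnsley and Harrington [BH]. In the variable $c=1/\lambda$, the set $M_h$ is the connectedness locus $\mathcal M_{h+1}$ studied by Espigulé and Juher [EJ]. It is the closure, outside the closed unit disk, of the roots of integer polynomials of height at most $h$. The alphabet $\{-1,1\}$ gives the closure in $\mathbb D$ of the Littlewood roots, and $\{0,1\}$ gives the set of Odlyzko and Poonen [OP].

### Previous results

Calegari, Koch and Walker [CKW] proved Bandt's conjecture [Ba] that the interior of $M_1$ is dense off the real axis. The same holds for $M_h$ with $h\ge19$ by [EJ], and for every $h$ by Espigulé [E2] and Kewarth [K]. Each $M_h$ has infinitely many holes [CKW, E1].

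Less is known about the boundary.

* Kewarth [K] proved that $\partial M_h$ has zero area and that the open set condition holds at its non-real points.
* Espigulé [E3, Theorem D] proved for $h\ge19$ that compact subsets of $\partial M_h\setminus\mathbb R$ have packing dimension less than $2$. The gap depends on the compact set. For smaller $h$ his result holds in an explicit lens.
* Algebraic boundary points are known through particular examples and families [CKW, SP, E3].

Calegari, Koch and Walker conjectured that **the algebraic points of $\partial M_1$ are dense in $\partial M_1$**. The obvious algebraic points are of no use here: every non-real zero in $\mathbb D$ of a polynomial in $\mathcal F$ is an interior point of $M_h$ [K, Theorem 1.1].

### New results

Following the terminology of [Ba, So], call $\lambda$ a *landmark point* if $Z(\lambda)$ consists of a single series $f$, the coefficients of $f$ are eventually periodic, and $f'(\lambda)\ne0$. These are the analogues of Misiurewicz parameters.

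**Theorem A.** *For every finite $A\subset\mathbb R$ with at least two elements, the landmark points lying in $\partial M_A\setminus\mathbb R$ are dense in $\partial M_A\setminus\mathbb R$.*

**Corollary B.** *If moreover $A\subset\mathbb Z$, the algebraic numbers in $\partial M_A$ are dense in $\partial M_A$. In particular, the conjecture of Calegari, Koch and Walker holds.*

Solomyak [So] proved that $M_1$ is asymptotically self-similar about every non-real landmark point of modulus at most $2^{-1/2}$. By Theorem A, this self-similarity occurs at a dense set of points of $\partial M_1\setminus\mathbb R$.

**Theorem C.** *Let $h\ge1$. Every continuum in $\partial M_h\setminus\mathbb R$ with more than one point has Hausdorff dimension greater than $1$. For every open set $V$ meeting $\partial M_h\setminus\mathbb R$,*
$$
1<\dim_H(\partial M_h\cap V)\le\dim_P\partial M_h<2 .
$$

Thus the non-real boundary contains no rectifiable arc, and the boundary of every hole has dimension greater than $1$. To my knowledge, no lower bound beyond the trivial value $1$ was known for any $h$. The upper bound holds for all $h$ and is uniform up to the real axis. It contrasts with Shishikura's theorem [Sh] that the boundary of the quadratic Mandelbrot set has dimension $2$.

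A companion conjecture in [CKW] says that holes accumulate at every non-real boundary point. That conjecture is not proved here.

### Method

We study the points at which $M_A$ is supported, to first order, by a half-plane. At such a point the coefficients of every vanishing series are governed by a circle rotation, as they are at the extreme points of a self-similar set (compare [CW]). The main step, in §3, is a rigidity argument: two different series cannot both persist at all nearby supported points. This yields a boundary point with a single series, and a closing argument in §4 makes that series eventually periodic.

Theorem C is proved in §§5–7, independently of Theorem A.

### Conventions

We write $M=M_A$ and
$$
\langle v,w\rangle=\operatorname{Re}(\bar vw),\quad [w]=\frac w{|w|},\quad \sigma^mf=\sum_{k\ge0}f_{m+k}z^k,\quad D_z=\Big\{\sum_{k\ge0}a_kz^k:a_k\in A\Big\}.
$$
The compact set $D_z$ depends continuously on $z$. Let $q(\lambda)$ be the least $q\ge1$ with $\lambda^q\in\mathbb R$, and put $q(\lambda)=\infty$ if there is none.

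Power series with coefficients in a fixed finite set form a compact space, in which coefficientwise convergence is the same as locally uniform convergence on $\mathbb D$. We pass to convergent subsequences freely.

We often use the following linearization. Suppose that $f^i\in Z(\lambda_i)$, $f^i\to f$, $\lambda_i\to\lambda\in\mathbb D$, $f'(\lambda)\ne0$ and $k_i\to\infty$. Then, uniformly for bounded $\zeta$,
$$
z=\lambda_i-\zeta\,\frac{\lambda_i^{k_i}}{f'(\lambda)}\quad\Longrightarrow\quad \frac{f^i(z)}{z^{k_i}}=-\zeta+o(1).\tag{1}
$$
This follows from Taylor's formula and the fact that $(z/\lambda_i)^{k_i}\to1$.

## 2. Exposed points

Call $\lambda\in M\setminus\mathbb R$ *exposed* if there is a unit vector $\nu$ such that
$$
\langle\nu,z-\lambda\rangle\le o(|z-\lambda|)\qquad\text{as }z\to\lambda,\ z\in M.\tag{2}
$$
Exposed points are dense in $\partial M\setminus\mathbb R$, because a point of $M$ nearest to a given point outside $M$ satisfies (2).

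**Lemma 2.1.** *An exposed point $\lambda$ is not isolated in $M$, and $f'(\lambda)\ne0$ for all $f\in Z(\lambda)$.*

*Proof.* Write $f(z)=\alpha(z-\lambda)^s+\cdots$ with $\alpha\neq0$. Choose $t_k\ne0$ with $f_k+t_k\in A$. By Rouché's theorem, as $k\to\infty$ the series $f+t_kz^k\in\mathcal F$ has a zero $\lambda+(1+o(1))\xi$ for each $s$-th root $\xi$ of $-t_k\lambda^k/\alpha$. Hence $\lambda$ is not isolated.

If $s\ge3$, these zeros contradict (2). If $s=2$, then (2) forces $[-t_k\lambda^k/\alpha]\to-\nu^2$. Comparing $k$ with $k+1$ gives $\lambda\in\mathbb R$, a contradiction. ∎

The limits of $[z-\lambda]$ as $z\to\lambda$ in $M\setminus\{\lambda\}$ form a nonempty compact set $\Theta$. Condition (2) says that $\max_{\tau\in\Theta}\langle\nu,\tau\rangle\le0$. By rotating $\nu$, **we always arrange that this maximum equals $0$.** There is then a *tangential sequence*, that is, a sequence $w_i\in M\setminus\{\lambda\}$ with $w_i\to\lambda$ and $\langle\nu,[w_i-\lambda]\rangle\to0$.

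Call a sequence of exposed points $\lambda_i\to\lambda$ *flat* if
$$
\langle\nu,z_i-\lambda_i\rangle\le o(|z_i-\lambda_i|)\quad\text{for every sequence }z_i\to\lambda\text{ in }M.
$$
The constant sequence is flat. A flat sequence is *proper* if $\lambda_i\ne\lambda$ for all $i$, and we then write $\delta_i=|\lambda_i-\lambda|$.

**Lemma 2.2.** *For every tangential sequence $w_i$ there is a proper flat sequence with $\lambda_i-\lambda=(1+o(1))(w_i-\lambda)$.*

*Proof.* Translate so that $\lambda=0$, and put $r_i=|w_i|$. Choose positive $\varepsilon_i\to0$ such that $\langle\nu,w_i\rangle\ge-\varepsilon_i^2r_i$ and $\langle\nu,z\rangle\le\varepsilon_i^2|z|$ on $M\cap\overline B(0,4r_i)$. Let $\lambda_i$ maximize
$$
\langle\nu,z\rangle-\varepsilon_i|z-w_i|^2/r_i
$$
on this compact set. Comparison with $z=w_i$ gives
$$
|\lambda_i-w_i|^2\le5\varepsilon_ir_i^2,\qquad \langle\nu,\lambda_i\rangle\ge-\varepsilon_i^2r_i .
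$$
For large $i$, the point $\lambda_i$ is therefore nonzero, and it is a local maximum on $M$ of a smooth function with nonzero gradient there. So it is exposed.

Let $z_i\to0$ in $M$. If $|z_i|\le4r_i$, maximality gives $\langle\nu,z_i-\lambda_i\rangle\le10\varepsilon_i|z_i-\lambda_i|$. Otherwise $|z_i-\lambda_i|\ge|z_i|/2$, and (2) gives
$$
\langle\nu,z_i-\lambda_i\rangle\le o(|z_i|)+\varepsilon_i^2r_i=o(|z_i-\lambda_i|).\qquad∎
$$

**Lemma 2.3.** *Let $\lambda_i\to\lambda$ be flat, let $f^i\in Z(\lambda_i)$, and suppose $f^i\to f$.*

*(a) If $k_i\to\infty$ and $a_i\in A$, then*
$$
\limsup_i\ (a_i-f^i_{k_i})\,\big\langle\nu,[-\lambda_i^{k_i}/f'(\lambda)]\big\rangle\le0 .
$$

*(b) If $f^i_{k_i}\ne f_{k_i}$ and $[\lambda_i/\lambda]^{k_i}\to1$, then $\big\langle\nu,[\lambda^{k_i}/f'(\lambda)]\big\rangle\to0$.*

The last hypothesis in (b) holds if $\arg\lambda_i=\arg\lambda$. It also holds if the sequence is proper and $k_i=O(\log(1/\delta_i))$.

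*Proof.* (a) Put $t_i=a_i-f^i_{k_i}$. By (1) and Rouché's theorem, $f^i+t_iz^{k_i}\in\mathcal F$ has a zero
$$
z_i=\lambda_i-(t_i+o(1))\lambda_i^{k_i}/f'(\lambda).
$$
Apply flatness to $z_i$.

(b) We have $k_i\to\infty$ because $f^i\to f$. Apply (a) with $a_i=f_{k_i}$. Then apply (a) to the constant sequence $(\lambda,f)$ with $a_i=f^i_{k_i}$. The two inequalities have opposite signs, and $|f^i_{k_i}-f_{k_i}|$ is bounded below. ∎

**Lemma 2.4.** *If $q(\lambda)<\infty$ and $\lambda_i\to\lambda$ is a proper flat sequence, then $q(\lambda_i)\to\infty$.*

*Proof.* It suffices to show that $\arg\lambda_i\ne\arg\lambda$ for large $i$. Suppose instead that $\arg\lambda_i=\arg\lambda=\theta$ along a subsequence. Take $f^i\in Z(\lambda_i)$ with $f^i\to f$. The zeros of $f$ are isolated, so $f^i\neq f$ for large $i$.

Put $q=q(\lambda)\ge2$. The numbers $c_k=\langle\nu,[\lambda^k/f'(\lambda)]\rangle$ take finitely many values, and they vanish on at most one residue class modulo $q$. By Lemma 2.3(b), there is such a class $r$, and $f^i-f$ is supported on it for large $i$. Therefore
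$$
\lambda^{-r}f(\lambda_i)=\lambda^{-r}(f-f^i)(\lambda_i)\in\mathbb R .
$$
So the zeros of the real-analytic function
$$
t\mapsto\operatorname{Im}\big(\lambda^{-r}f(t\lambda)\big)=\sum_k f_k\operatorname{Im}(\lambda^{k-r})\,t^k
$$
accumulate at $t=1$. It follows that $f_k=0$ for all $k\not\equiv r\pmod q$.

On the other hand, $c_k=\pm\sin((k-r)\theta)$ with a fixed sign. Thus $c_k$ takes opposite nonzero values on the two classes $k\equiv r\pm1\pmod{2q}$. By Lemma 2.3(a) for the constant sequence, $f_k$ eventually equals $\max A$ on one class and $\min A$ on the other. These two values cannot both be zero. ∎

## 3. A boundary point with a single series

**Proposition 3.1.** *Every open set $V$ meeting $\partial M\setminus\mathbb R$ contains an exposed point $\lambda$ with $Z(\lambda)=\{f\}$ and the following property. For some $c>0$,*
$$
|g(\lambda)|\ge c|\lambda|^m\quad\text{whenever }g\in\mathcal F\text{ first differs from }f\text{ at index }m.\tag{3}
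$$

We may assume that $V$ has compact closure in $\mathbb D\setminus\mathbb R$. Define the finite sets
$$
T=\{a/b:\ a,b\in(A-A)\setminus\{0\}\},\qquad S=\{a-tb:\ a,b\in A-A,\ t\in T\}\supset A-A .
$$
Call a power series $H$ *$\lambda$-sparse* if its coefficients lie in $S$, $H_0\ne0$, and $H_k=0$ whenever $\lambda^k\notin\mathbb R$. For such a series,
$$
|H(\lambda)-H_0|\le \max_{s\in S}|s|\cdot\frac{|\lambda|^{q(\lambda)}}{1-|\lambda|},\tag{4}
$$
where $|\lambda|^\infty=0$. Choose $q_0$ so large that the right side is less than $\min_{s\in S\setminus\{0\}}|s|$ whenever $\lambda\in V$ and $q(\lambda)>q_0$.

Let $V'=\{\lambda\in V:q(\lambda)>q_0\}$. This is $V$ with finitely many lines removed, so it is open. By Lemmas 2.2 and 2.4 it contains an exposed point. By construction,
$$
H(\lambda)\ne0\quad\text{if }\lambda\in V'\text{ and }H\text{ is }\lambda\text{-sparse}.\tag{5}
$$

**Lemma 3.2.** *Let $\lambda\in V'$ be exposed, let $\lambda_i\to\lambda$ be flat, and let $f^i\in Z(\lambda_i)$ with $f^i\to f$. If $g^i\in\mathcal F$ first differs from $f^i$ at an index $m_i\to\infty$, then*
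$$
\liminf_i |g^i(\lambda_i)|/|\lambda_i|^{m_i}>0 .
$$

*Proof.* Write $g^i-f^i=z^{m_i}H^i$. If the conclusion fails, then along a subsequence $H^i\to H$ with $H_0\ne0$ and $H(\lambda)=0$. We may also assume $[-\lambda_i^{m_i}/f'(\lambda)]\to u$.

Lemma 2.3(a), applied with $k_i=m_i+k$, gives $H_k\langle\nu,u\lambda^k\rangle\le0$ for every $k\geq0$. These numbers sum to $\langle\nu,uH(\lambda)\rangle=0$, so they all vanish. Since $H_0\ne0$, we get $u\perp\nu$. Hence $H_k\ne0$ implies $\lambda^k\in\mathbb R$. So $H$ is $\lambda$-sparse, contrary to (5). ∎

Applied to the constant sequence, Lemma 3.2 shows that every point of the compact set $Z(\lambda)$ is isolated. So $Z(\lambda)$ is finite for every exposed $\lambda\in V'$.

Call an exposed point of $V'$ *minimal* if $\#Z(\lambda)$ is as small as possible among the exposed points of $V'$.

**Lemma 3.3.** *Let $\lambda$ be minimal and let $\lambda_i\to\lambda$ be flat. Then $\lambda_i$ is minimal for large $i$, and every $f\in Z(\lambda)$ is the limit of a sequence $f^i\in Z(\lambda_i)$.*

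*Proof.* By compactness, $Z(\lambda_i)$ eventually lies in any given neighborhood of $Z(\lambda)$. By Lemma 3.2, two distinct elements of $Z(\lambda_i)$ cannot tend to the same element of $Z(\lambda)$ along a subsequence. Since $\#Z(\lambda_i)\ge\#Z(\lambda)$, there is eventually exactly one element of $Z(\lambda_i)$ near each element of $Z(\lambda)$. ∎

This persistence forces the derivatives of the vanishing series to be related.

**Lemma 3.4.** *If $\lambda$ is minimal and $f,g\in Z(\lambda)$, then $g'(\lambda)=t\lambda^jf'(\lambda)$ for some $t\in T$ and $j\in\mathbb Z$.*

*Proof.* Take a proper flat sequence and $f^i\to f$ as in Lemma 3.3. Let $k_i\to\infty$ be the first index at which $f^i$ differs from $f$. Then
$$
\delta_i\asymp|f(\lambda_i)|=|(f-f^i)(\lambda_i)|=O(|\lambda_i|^{k_i}),
$$
so $k_i=O(\log(1/\delta_i))$. By Lemma 2.3(b), $\langle\nu,[\lambda^{k_i}/f'(\lambda)]\rangle\to0$.

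Along a subsequence, choose a fixed $b\ne0$ with $f_{k_i}+b\in A$. By (1), the zeros of $f+bz^{k_i}$ near $\lambda$ form a tangential sequence. Lemma 2.2 now gives a new proper flat sequence, which we again call $\lambda_i$, with
$$
\lambda_i-\lambda=-(1+o(1))\,b\lambda^{k_i}/f'(\lambda).
$$

Take $g^i\in Z(\lambda_i)$ with $g^i\to g$. Write $g^i-g=z^{m_i}H^i$ with $H^i_0\ne0$, and assume $H^i\to H$. As before, $m_i=O(\log(1/\delta_i))$. If $H_k\ne0$, Lemma 2.3(b) shows that both $[\lambda^{m_i}/g'(\lambda)]$ and $[\lambda^{m_i+k}/g'(\lambda)]$ become perpendicular to $\nu$. Hence $\lambda^k\in\mathbb R$. Thus $H$ is $\lambda$-sparse and $H(\lambda)\neq0$.

We have $(\lambda_i/\lambda)^{m_i}\to1$ and
$$
\lambda_i^{m_i}H^i(\lambda_i)=-g(\lambda_i)=(1+o(1))\,b\lambda^{k_i}g'(\lambda)/f'(\lambda).
$$
So $m_i-k_i$ is bounded, and for some integer $j$,
$$
g'(\lambda)/f'(\lambda)=\lambda^jH(\lambda)/b,\qquad H_0/b\in T.\tag{6}
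$$
If $q(\lambda)=\infty$, then $H$ is constant and the proof is complete.

If $q(\lambda)<\infty$, apply (6) at the minimal points $\lambda_i$, to series converging to $f$ and $g$. By Lemma 2.4 and (4), the ratio of their derivatives is $\lambda_i^{j_i}(t_i+o(1))$ with $t_i\in T$. This ratio tends to $g'(\lambda)/f'(\lambda)\ne0$, so $j_i$ is bounded. Pass to a subsequence on which $(t_i,j_i)$ is constant. ∎

*Proof of Proposition 3.1.* Let $\lambda$ be minimal and let $f,g\in Z(\lambda)$. We show that $f=g$.

Take a proper flat sequence, and take $f^i,g^i\in Z(\lambda_i)$ converging to $f,g$. Apply Lemma 3.4 at each $\lambda_i$. The exponents are bounded, so along a subsequence
$$
(g^i)'(\lambda_i)=t\lambda_i^j(f^i)'(\lambda_i)
$$
with fixed $t$ and $j$. In the limit, $g'(\lambda)=t\lambda^jf'(\lambda)$. Put
$$
F=g-tz^jf,\qquad F^i=g^i-tz^jf^i,\qquad Q^i=F^i-F .
$$
Then $F(\lambda)=0$ and $F^i(\lambda_i)=(F^i)'(\lambda_i)=0$.

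Suppose $F\not\equiv0$, and let $s$ be its order of vanishing at $\lambda$. Then
$$
|Q^i(\lambda_i)|=|F(\lambda_i)|\asymp\delta_i^s,\qquad
\left|\frac{(Q^i)'(\lambda_i)}{Q^i(\lambda_i)}\right|=\left|\frac{F'(\lambda_i)}{F(\lambda_i)}\right|\asymp\frac1{\delta_i}.\tag{7}
$$
The series $Q^i=(g^i-g)-tz^j(f^i-f)$ has coefficients in $S$. Write $Q^i=z^{m_i}H^i$ with $H^i_0\ne0$, and assume $H^i\to H$. We have $m_i\to\infty$, and the first estimate in (7) gives $m_i=O(\log(1/\delta_i))$.

Suppose $H_k\ne0$. For large $i$, either $g^i$ differs from $g$ at index $m_i+k$, or $f^i$ differs from $f$ at index $m_i+k-j$. Moreover,
$$
\lambda^{m_i+k-j}/f'(\lambda)=t\,\lambda^{m_i+k}/g'(\lambda).
$$
So in both cases Lemma 2.3(b) gives $\langle\nu,[\lambda^{m_i+k}/g'(\lambda)]\rangle\to0$. This also applies to $k=0$, and therefore $\lambda^k\in\mathbb R$.

Thus $H$ is $\lambda$-sparse and $H(\lambda)\ne0$. Consequently
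$$
\frac{(Q^i)'(\lambda_i)}{Q^i(\lambda_i)}=\frac{m_i}{\lambda_i}+O(1)=O(\log(1/\delta_i)),
$$
which contradicts (7). Hence $g=tz^jf$. Both series have constant term $1$, so $g=f$.

For all large $m$, inequality (3) follows from Lemma 3.2 applied to the constant sequence. The series that first differ from $f$ at one of the finitely many remaining indices form a compact set disjoint from $Z(\lambda)$. So (3) holds for them too after decreasing $c$. ∎

## 4. Proofs of Theorem A and Corollary B

The passage from a periodic point in the dynamical plane to the parameter plane is in the spirit of [So, CKW, E3]. Estimate (3) is what supplies the periodic point.

*Proof of Theorem A.* Let $\lambda,f,c$ be as in Proposition 3.1. We find landmark points of $\partial M$ arbitrarily close to $\lambda$.

Choose a sequence of indices $m\to\infty$ along which $\sigma^mf\to x$ and $[-\lambda^m/f'(\lambda)]\to u$. Put $p=x(\lambda)$. By Lemma 2.3(a),
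$$
(a-x_k)\langle\nu,u\lambda^k\rangle\le0\qquad(a\in A,\ k\ge0).
$$
So $p$ maximizes $w\mapsto\langle\nu,uw\rangle$ on $D_\lambda$. In particular $p\in\partial D_\lambda$.

Let $L$ be a common Lipschitz constant near $\lambda$ for the members of $\mathcal F$. Fix $0<r<c/2$ with $2rL<c|f'(\lambda)|$. Put $W=\overline B(p,r)$, and choose $y_0\in W\setminus D_\lambda$.

Take two indices $m<m'$ from our sequence. Below, $o(1)$ refers to $m\to\infty$. Put $N=m'-m$ and
$$
P(z)=\sum_{k<m}f_kz^k,\qquad Q(z)=\sum_{k<N}f_{m+k}z^k,
$$
$$
\phi(z)=-P(z)/z^m,\qquad T_z(y)=Q(z)+z^Ny .
$$
Let $\Delta$ be the closed disk of points $z=\lambda-\zeta\lambda^m/f'(\lambda)$ with $|\zeta|\le2r$. For large $m$ we have $y_0\notin D_z$ for all $z\in\Delta$, and the following four statements hold.

**(i)** *For every holomorphic $y:\Delta\to W$, the function $\phi-y$ has exactly one zero in $\Delta$, counted with multiplicity.*

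By (1), $\phi(z)=\sigma^mf(z)-f(z)/z^m=p+\zeta+o(1)$. Since $|y-p|\le r$, Rouché's theorem applies on $|\zeta|=2r$.

**(ii)** *If $z\in\Delta$, every $g\in Z(z)$ agrees with $f$ at all indices less than $m$.*

Otherwise (3) gives $|g(z)|\ge c|\lambda|^m-L|z-\lambda|>0$.

**(iii)** *$T_z(W)\subset W$ for $z\in\Delta$.*

We have
$$
T_z(y)=\sigma^mf(z)+z^N\big(y-\sigma^{m'}f(z)\big),\tag{8}
$$
and both shifted series equal $p+o(1)$ on $\Delta$. Hence $|T_z(y)-p|\le|\lambda|r+o(1)$ for $y\in W$.

**(iv)** *If $z\in\Delta$ and $y\in W$, every expansion $T_z(y)=\sum a_kz^k$ with $a_k\in A$ begins with the block $f_m,\dots,f_{m'-1}$.*

Suppose the first disagreement is at an index $j<N$, and put $H(w)=\sum_k a_{j+k}w^k$. By (8),
$$
|H(z)-\sigma^{m+j}f(z)|=|z|^{N-j}\,|y-\sigma^{m'}f(z)|\le r+o(1).
$$
Now apply (3) to the series that agrees with $f$ before index $m+j$ and continues with $H$. It gives $|H(\lambda)-\sigma^{m+j}f(\lambda)|\ge c$. Since $z=\lambda+o(1)$ and $r<c/2$, this is a contradiction.

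Fix such a large $m$. By (iii), the fixed point $y_\infty(z)=Q(z)/(1-z^N)$ of $T_z$ lies in $W$. By (i), the eventually periodic series
$$
\tilde f=P+\frac{z^mQ}{1-z^N}=z^m(y_\infty-\phi)\in\mathcal F
$$
has a simple zero $\mu\in\Delta$.

Let $g\in Z(\mu)$. By (ii), $g$ begins with $P$, and the coefficients of $\sigma^mg$ give an expansion of $\phi(\mu)=y_\infty(\mu)$. Repeated use of (iv) shows that $g=\tilde f$. So $\mu$ is a landmark point.

It remains to show that $\mu\in\partial M$. Put $y_n(z)=T_z^n(y_0)\in W$. By (iv) and induction, $y_n(z)\notin D_z$ for $z\in\Delta$. Let $\mu_n\in\Delta$ solve $\phi=y_n$. Then $\phi(\mu_n)\notin D_{\mu_n}$, so $\mu_n\notin M$ by (ii). Since $y_n\to y_\infty$ uniformly, the uniqueness in (i) gives $\mu_n\to\mu$. Hence $\mu\in\partial M$.

Finally, $\Delta$ shrinks to $\lambda$ as $m\to\infty$. ∎

*Proof of Corollary B.* An eventually periodic member of $\mathcal F$ is a nonzero rational function over $\mathbb Q$, so its zeros are algebraic. By Theorem A, it remains to treat a real point $x\in\partial M$ that is not a limit of non-real boundary points.

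The open upper and lower halves of a small disk $B$ about $x$ miss $\partial M$. By conjugation symmetry, either both lie in $M$ or both miss $M$. In the first case $x$ would be an interior point. So $M\cap B\subset\mathbb R$, and every point of $M\cap B$ is a boundary point.

Take $f\in Z(x)$ and replace a distant tail of its coefficients by a constant tail. By Hurwitz's theorem, the resulting series have zeros converging to $x$. These zeros are algebraic boundary points. ∎

## 5. Interior points for bounded height

From now on $A=\{-h,\dots,h\}$. We use three known facts.

1. If $\lambda\in M$, the set $E_\lambda=\{\sum_{k\ge0} b_k\lambda^k:b_k\in\{0,\dots,h\}\}$ is connected [EJ, Proposition 2.2]. Clearly $D_\lambda=E_\lambda-E_\lambda$.
2. Every $\lambda\in\partial M$ satisfies $(h+1)^{-1}\le|\lambda|\le(h+1)^{-1/2}$. The lower bound is the triangle inequality. The upper bound holds because $M$ contains the annulus $(h+1)^{-1/2}\le|z|<1$ [EJ, Proposition 2.5].
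3. If $\lambda\in\partial M\setminus\mathbb R$ and $f\in Z(\lambda)$, then $f'(\lambda)\neq0$ [BBBP; K, §2]. Otherwise $\lambda$ and $\bar\lambda$ would both be multiple zeros. Jensen's and Parseval's formulas on $|z|^2=4/5$ would then give $\frac{16}{25}(h+1)^2\le\sqrt{1+4h^2}$, which is false.

The next lemma uses the standard crossing fact: in a rectangle, a continuum joining the left and right sides meets every continuum joining the top and bottom. Related arguments appear in [EJ, Appendix A] and, for sums of continua, in [BJJ].

**Lemma 5.1.** *Let $\lambda\in M\setminus\mathbb R$. For some $\epsilon=\pm1$, the parallelogram with vertices $0,\ \epsilon\lambda,\ 1,\ 1-\epsilon\lambda$ lies in $\{0,1\}+\lambda D_\lambda$.*

*Proof.* Take $f\in Z(\lambda)$. Put $a=f_1$, $u=\lambda$, $v=1+a\lambda$ and $E=\lambda^2E_\lambda$. The equation $f(\lambda)=0$ shows that $u,v\in\lambda^2D_\lambda=E-E$.

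Let $w=su+tv$ with $s,t\in[0,1]$. The sets
$$
X=E\cup(E+u),\qquad Y=\big(E\cup(E-v)\big)+w
$$
are continua. Use affine coordinates with basis $u,v$ in which $E$ has bounding box $[0,\alpha]\times[0,\beta]$. Then $X$ has bounding box $[0,\alpha+1]\times[0,\beta]$, and $Y$ has bounding box $[s,s+\alpha]\times[t-1,t+\beta]$. By the crossing fact they meet. Hence
$$
[0,1]u+[0,1]v\subset\{0,u,v,u+v\}+\lambda^2D_\lambda .
$$
Translate by $d\lambda$, where $d,\ d+1,\ a+d,\ a+d+1\in A$. We find that $\{0,1\}+\lambda D_\lambda$ contains
$$
\{s+t\lambda:\ 0\le s\le1,\ d\le t-as\le d+1\}.
$$
If $a<0$, use $d=0,\dots,|a|-1$. If $a=0$, use $d=-1,0$. In both cases the union contains the region $0\le s\le 1$, $-s\le t\le1-s$, so $\epsilon=1$ works. If $a>0$, use $d=-a,\dots,-1$. The union then contains the region $0\le s\le1$, $s-1\le t\le s$, so $\epsilon=-1$ works. ∎

For $\lambda\in M\setminus\mathbb R$, let $U_\lambda$ be the set of $w$ for which there is $r>0$ with
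$$
B(w,r)\subset D_\mu\quad\text{for all }\mu\in M\cap B(\lambda,r).
$$
Then $U_\lambda\subset D_\lambda$ and $A+\lambda U_\lambda\subset U_\lambda$.

**Lemma 5.2.** *The set $U_\lambda$ contains the rhombus $\{s+t\lambda:|s-\frac12|+|t|<\frac12\}$. It meets every line that has points of $D_\lambda$ strictly on both sides.*

*Proof.* The rhombus lies in both parallelograms of Lemma 5.1 and varies continuously with $\lambda$. So $U_\lambda$ contains it, together with its translates by $-h,\dots,h-1$.

For $\mu\in M$ near $\lambda$, Lemma 5.1 and the inclusions $\pm\mu D_\mu\subset D_\mu$ show that $D_\mu$ contains the triangles with vertices $0,(\epsilon\mu)^k,(\epsilon\mu)^{k+1}$ for $k\ge0$. Since $\lambda$ is non-real, these triangles cover a disk about $0$ whose radius is bounded below. So $0\in U_\lambda$, and hence $[-h,h]\subset U_\lambda$.

By invariance, $U_\lambda$ contains the polygonal path through the partial sums of any series $\sum a_k\lambda^k$ with $a_k\in A$, starting at $0$. The union of these paths is connected and dense in $D_\lambda$. This gives the second assertion. ∎

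The nearest-point argument in the next proof is that of Kewarth [K, §4]. It plays the role of the traps of [CKW].

**Lemma 5.3.** *Suppose that $\lambda_i\to\lambda\in\partial M\setminus\mathbb R$, $f^i\in Z(\lambda_i)$, $f^i\to f$, $m_i\to\infty$ and $\sigma^{m_i}f^i\to x$. If*
$$
z_i=\lambda_i-\zeta_i\lambda_i^{m_i}/f'(\lambda)\in\partial M\quad\text{and}\quad\zeta_i\to\zeta,
$$
*then $x(\lambda)+\zeta\notin U_\lambda$.*

*Proof.* Move each $z_i$ slightly, without changing $\zeta$, so that $z_i\notin M$. Let $\mu_i$ be a nearest point of $M$ to $z_i$, at distance $d_i>0$. Then $\mu_i\to\lambda$.

Put $P_i=\sum_{k<m_i}f^i_kz^k$. By (1),
$$
y_i:=-P_i(z_i)/z_i^{m_i}\to x(\lambda)+\zeta .
$$
If the limit lies in $U_\lambda$, then for large $i$ we have $y_i=H^i(\mu_i)$ for a series $H^i$ with coefficients in $A$. The series $g^i=P_i+z^{m_i}H^i\in\mathcal F$ satisfies
$$
|g^i(z_i)|=|z_i|^{m_i}\,|H^i(z_i)-H^i(\mu_i)|=o(d_i).
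$$
Since $g^i\to f$ and $f'(\lambda)\ne0$, the series $g^i$ has a zero within $o(d_i)$ of $z_i$. This contradicts the definition of $d_i$. ∎

## 6. The upper bound in Theorem C

Near the real axis, the rhombus of Lemma 5.2 becomes thin. We use a norm in which it is a ball.

Fix $\lambda_0\in\partial M\setminus\mathbb R$ and $f^0\in Z(\lambda_0)$. Consider the pairs $(\lambda,f)$ near $(\lambda_0,f^0)$ with $\lambda\in\partial M$ and $f\in Z(\lambda)$. Let $X$ be the set of their first coordinates. We show that, for a small enough neighborhood, $X$ has upper box dimension at most $2-\varepsilon$, where $\varepsilon>0$ depends only on $h$. Countably many such sets cover $\partial M\setminus\mathbb R$, so this gives $\dim_P\partial M<2$.

For real $s,t$ put $\|s+t\lambda_0\|=|s|+|t|$. For $k\ge1$ we have
$$
\lambda_0^k=-|\lambda_0|^2t_{k-1}+t_k\lambda_0,\qquad t_k=\frac{\operatorname{Im}\lambda_0^k}{\operatorname{Im}\lambda_0},\qquad |t_k|\le k|\lambda_0|^{k-1}.
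$$
Since $|\lambda_0|\le2^{-1/2}$, multiplication by $\lambda_0^k$ has operator norm at most $C(3/4)^k$, with $C$ absolute. Hence $\|w-\frac12\|\le L:=1+4Ch$ for all $w\in D_{\lambda_0}$.

Put $b=(f^0)'(\lambda_0)$ and $\|w\|_{\lambda,m}=\|bw/\lambda^m\|$. If the neighborhood is small and $m$ is large, the following holds.

**(P)** *Each $\lambda\in X$ is within $\|\cdot\|_{\lambda,m}$-distance $L$ of the center of a $\|\cdot\|_{\lambda,m}$-ball of radius $\frac14$ that misses $\partial M$.*

Indeed, take the center $\lambda-(\frac12-\sigma^mf(\lambda_0))\lambda^m/b$. A sequence of counterexamples with $(\lambda,f)\to(\lambda_0,f^0)$ and $m\to\infty$ would give, by Lemma 5.3, a point $w\notin U_{\lambda_0}$ with $\|w-\frac12\|\le\frac14$. This contradicts Lemma 5.2.

Choose an integer $p\ge1$ with $4LC(3/4)^p\le\frac1{16}$, and put $\kappa=(192L)^{-2}$. Then choose a multiple $n$ of $p$ with
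$$
16(4L+1)^2(1-\kappa)^{n/p}\le\tfrac14 .
$$
These constants depend only on $h$.

Fix $\lambda\in X$ and put
$$
Y=Y(\lambda,m)=\{y\in X:\|y-\lambda\|_{\lambda,m}\le1\},\qquad \|w\|_k=\|bw/(\lambda^m\lambda_0^k)\| .
$$
For $y\in Y$ and $0\le k\le n$, the ratio $y^{m+k}/(\lambda^m\lambda_0^k)$ is as close to $1$ as we wish, provided the neighborhood is small and $m$ is large. So we may assume that $\|\cdot\|_{y,m+k}$ and $\|\cdot\|_k$ agree within a factor of $2$.

Let $Y_k$ be the open $4L$-neighborhood of $Y$ for $\|\cdot\|_k$. Work in this norm, and take a maximal $8L$-separated subset of $Y$. The balls of radius $12L$ about its points cover $Y_k$, and the open balls of radius $4L$ are disjoint. By (P), each of the latter contains an open ball of radius $\frac1{16}$ whose points are at distance more than $\frac1{16}$ from $Y$. By the choice of $p$, the set $Y_{k+p}$ lies in the $\frac1{16}$-neighborhood of $Y$. Therefore
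$$
\operatorname{area}(Y_{k+p})\le(1-\kappa)\operatorname{area}(Y_k).
$$

Let $\omega$ be the area of the unit ball of $\|\cdot\|_0$. Then $\operatorname{area}(Y_0)\le(4L+1)^2\omega$, and the unit ball of $\|\cdot\|_n$ has area $|\lambda_0|^{2n}\omega$. So a maximal $\frac12$-separated subset of $Y$ for $\|\cdot\|_n$ has at most $\frac14|\lambda_0|^{-2n}$ points. Thus $Y(\lambda,m)$ is covered by that many sets $Y(y,m+n)$ with $y\in X$.

Put $\rho=\sup_{\lambda\in X}|\lambda|$. For a small neighborhood, $\frac14|\lambda_0|^{-2n}\le\frac12\rho^{-2n}$. The sets $Y(\lambda,m)$ have Euclidean diameter $O(\rho^m)$. Iterating the covering gives
$$
\overline{\dim}_BX\le2-\frac{\log2}{n\log(1/\rho)}\le2-\frac{\log 2}{n\log(h+1)} .\qquad∎
$$

## 7. The lower bound in Theorem C

Say that a set $K$ is *$\beta$-straight at $(z,r)$* if some segment of length $2r$ centered at $z$ lies within distance $\beta r$ of $K$.

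We first show that very few points of $\partial M$ are straight at most scales. We then use the principle that wiggly continua have dimension greater than one. This principle is due to Bishop and Jones [BJ], with an averaged version in [GJM]. We prove the form that we need.

Let $K\subset\partial M\setminus\mathbb R$ be a continuum with more than one point. By compactness and Fact 3, the numbers $|f'(\lambda)|$ with $\lambda\in K$ and $f\in Z(\lambda)$ are bounded below. Fix $R$ such that $R|f'(\lambda)|\ge\operatorname{diam}D_\lambda$ for all these pairs.

### Straightness determines coefficients

**Lemma 7.1.** *Let $\lambda_i\in K$, $\lambda_i\to\lambda$, $f^i\in Z(\lambda_i)$, $f^i\to f$, $m_i\to\infty$ and $\sigma^{m_i}f^i\to x$. Suppose $K$ is $\beta_i$-straight at $(\lambda_i,r_i)$ in the direction $\tau_i$, where $\beta_i\to0$ and $R\le r_i/|\lambda_i|^{m_i}\le2R$. Suppose also that $[\tau_if'(\lambda)/\lambda_i^{m_i}]\to u$. Then, with one fixed sign,*
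$$
x_k=\pm h\operatorname{sgn}\operatorname{Im}(\lambda^k/u)\quad\text{whenever }\operatorname{Im}(\lambda^k/u)\ne0 .
$$

*Proof.* By Lemma 5.3, $x(\lambda)+tu\notin U_\lambda$ for all real $t$ with $|t|\le\operatorname{diam}D_\lambda$. Since $x(\lambda)\in D_\lambda$ and $U_\lambda\subset D_\lambda$, the whole line $x(\lambda)+\mathbb Ru$ misses $U_\lambda$. By Lemma 5.2, $x(\lambda)$ maximizes or minimizes $\operatorname{Im}(w/u)$ on $D_\lambda$. The coefficients can be optimized independently, which gives the formula. ∎

**Lemma 7.2.** *$K$ contains a point $\lambda$ with $q(\lambda)=\infty$.*

*Proof.* Otherwise the argument takes countably many values on $K$, so it is constant. Then $K$ is a segment of a ray $\mathbb R_+\tau$, with $|\tau|=1$ and $2\le q=q(\tau)<\infty$.

Let $\lambda$ be an inner point of this segment, let $f\in Z(\lambda)$, and put $s_k=\operatorname{sgn}\operatorname{Im}(\lambda^{k-1}/f'(\lambda))$. This sequence is periodic, and it is nonzero outside some residue class $r$ modulo $q$.

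By Lemma 7.1 and compactness, for all large $m$ the triple $(f_m,f_{m+1},f_{m+2})$ agrees with $\pm h(s_m,s_{m+1},s_{m+2})$ wherever the latter is nonzero. No two consecutive $s_k$ vanish, so the sign is eventually independent of $m$. Hence $G=\sum_{k\not\equiv r}f_kz^k$ is nonzero and eventually periodic.

Since $f(\lambda)=0$, the number $t=|\lambda|$ is a zero of the nonzero power series
$$
\operatorname{Im}\big(\tau^{-r}G(t\tau)\big)=\sum_{k\not\equiv r}f_k\operatorname{Im}(\tau^{k-r})\,t^k .
$$
There are countably many pairs $(G,r)$, and each allows countably many $t$. So $K$ is countable, a contradiction. ∎

Fix $q_1$ with $(2h+1)^{1/q_1}\le2^{1/20}$. Every point of a nontrivial continuum lies in arbitrarily small nontrivial subcontinua. By Lemma 7.2, we may therefore shrink $K$ and assume that $q(\lambda)\ge q_1$ on $K$.

**Lemma 7.3.** *There are $\beta,\eta\in(0,\frac13)$ with the following property. Let $\mathcal E$ be the set of $\lambda\in K$ for which*
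$$
\{j\geq1:\ K\text{ is }2\beta\text{-straight at }(\lambda,2^{-j})\}
$$
*has upper density greater than $1-3\eta$. Then $\dim_H\mathcal E\le\frac25$.*

*Proof.* Call a block $(a_0,\dots,a_{\ell-1})\in A^\ell$ *extremal* if, for some $\lambda\in K$ and $|u|=1$, we have $a_k=h\operatorname{sgn}\operatorname{Im}(\lambda^k/u)$ whenever this sign is nonzero.

The sign pattern is constant on each face of an arrangement of $O(\ell^2)$ lines in the square of pairs $(\arg\lambda,\arg u)$. So there are $O(\ell^4)$ patterns. Those arising from $K$ have at most $\ell/q_1+1$ zeros. Fix $\ell$ so large that there are at most $2^{\ell/10}$ extremal blocks.

For $\lambda\in K$, define the integer $j(m)$ by $R|\lambda|^m\le2^{-j(m)}<2R|\lambda|^m$. By Lemma 7.1 and compactness, there are $\beta$ and $m_0$ with the following property. If $m\ge m_0$, $f\in Z(\lambda)$, and $K$ is $2\beta$-straight at $(\lambda,2^{-j(m)})$, then $(f_m,\dots,f_{m+\ell-1})$ is extremal.

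By Fact 2, the map $m\mapsto j(m)$ is at most two-to-one, and $j(m)\le m\log_2(h+1)+O(1)$.

Let $\lambda\in\mathcal E$ and $f\in Z(\lambda)$. For infinitely many $n$, at most $7\eta n\log_2(h+1)$ indices $m\le n$ fail to start an extremal block. Read $f_1\dots f_n$ from left to right, taking an extremal block whenever possible and a single letter otherwise. For large such $n$, this uses at most $8\eta n\log_2(h+1)$ single letters.

Choose $\eta$ so small that the positions and values of these letters have at most $2^{n/10}$ possibilities. The blocks also have at most $2^{n/10}$ possibilities. So $1+f_1z+\dots+f_nz^n$ belongs to a list of at most $2^{n/5}$ polynomials, and the list does not depend on $\lambda$ or $f$.

Since $|f'(\lambda)|$ is bounded below, $\lambda$ is within $O(|\lambda|^n)=O(2^{-n/2})$ of a root of this polynomial. Thus every point of $\mathcal E$ lies, for infinitely many $n$, in a fixed union of at most $n2^{n/5}$ disks of radius $O(2^{-n/2})$. This gives $\dim_H\mathcal E\le\frac25$. ∎

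### Short curves are straight at most scales

**Lemma 7.4.** *Given $\Lambda\ge1$ and $\beta,\eta\in(0,1)$, the following holds for all large $N$. Let $\gamma:[0,1]\to\mathbb C$ be $\Lambda$-Lipschitz, with image $\Gamma$ of diameter at least $1$. Call $z\in\Gamma$ good if $\Gamma$ is $\beta$-straight at $(z,2^{-j})$ for at least $(1-\eta)N$ values $j\in\{1,\dots,N\}$. Then the projection of the good points onto some line has measure at least $\frac12$.*

*Proof.* Choose a line onto which $\Gamma$ projects with length at least $1$. Discard all dyadic intervals $I$ with $\operatorname{diam}\gamma(I)<|I|/4$. The maximal ones have disjoint interiors, so their images project to a set of measure at most $\frac14$.

Fix a power of two $\theta\le\eta/(32\Lambda)$, and put $\varepsilon=\beta\theta/16$. Let $\gamma_k$ be the piecewise affine interpolant of $\gamma$ on the dyadic intervals of length $2^{-k}$. For $t\in[0,1]$, let $I$ be such an interval containing $t$. Call $k$ *bad for $t$* if either

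* $t$ is within $\theta|I|$ of an endpoint of $I$, or
* $\sup_I|\gamma-\gamma_k|>\varepsilon|I|$.

Suppose $t$ is not discarded and $k$ is not bad for $t$. Then the chord $\gamma_k(I)$ has length at least $|I|/8$. So a segment of half-length $\theta|I|/8$ centered at $\gamma(t)$ lies within $2\varepsilon|I|$ of $\Gamma$. That is, $\Gamma$ is $\beta$-straight at $(\gamma(t),\theta2^{-k-3})$.

For each $k$, the first kind of badness occurs on a set of measure $2\theta$. For the second kind, fix $J$ with $\Lambda2^{-J}\le\varepsilon/2$. On a bad interval $I$ we have $\sup_I|\gamma_{k+J}-\gamma_k|\ge\varepsilon|I|/2$, and therefore
$$
\int_I|\gamma_{k+J}'-\gamma_k'|^2\ge\varepsilon^2|I|/4 .
$$
The functions $\gamma_k'$ form a martingale bounded by $\Lambda$. Orthogonality of its increments gives $\sum_k\|\gamma'_{k+J}-\gamma'_k\|_2^2\le J\Lambda^2$. So the mean number of bad $k<N$ is at most
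$$
2\theta N+4J\Lambda^2/\varepsilon^2\le\eta N/(8\Lambda)
$$
for large $N$.

Discard also the points $t$ with more than $\eta N/2$ bad values $k<N$. They have measure at most $1/(4\Lambda)$, so their images project to a set of measure at most $\frac14$. For large $N$, every remaining $t$ gives a good point. ∎

### Completion of the proof

Take $\beta,\eta$ from Lemma 7.3 and put $B=120^{1/\eta}$. Take $N\ge24$ large enough for Lemma 7.4 with $\Lambda=20B$, and such that $\eta N\ge1+\log_2(12/\beta)$. Put $\rho=2^{-N}$ and $r_n=r_0\rho^n$, where $r_0<\frac12\operatorname{diam}K$ is a power of two.

We build a tree of points of $K$, starting from any point at level $0$. Let $z$ be a node at level $n$, and put $r=r_n$. Choose a subcontinuum $K'\subset K\cap\overline B(z,r)$ that contains $z$ and a point at distance $r$ from $z$. Choose a maximal $5\rho r$-separated set $Y\subset K'$ containing these two points.

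If $\#Y\ge B/\rho$, call $z$ *rich*, and let its children be the points of $Y$.

Otherwise call $z$ *poor*. Since $K'$ is connected, joining the points of $Y$ at distance less than $10\rho r$ gives a connected graph. A walk around a spanning tree has length at most $20Br$ and diameter at least $r$, and it stays within $5\rho r$ of $K'$.

Apply Lemma 7.4 to this walk, rescaled by $1/r$. A maximal $15\rho r$-separated set of good points has at least $1/(60\rho)$ elements. Replace each by a point of $K'$ within $5\rho r$, and let these points be the children of $z$.

In both cases the children are $5\rho r$-separated. So the disks $\overline B(z,2r_n)$ are nested along the tree, and those at level $n$ are at distance at least $r_n$ from each other. They define a Cantor set in $K$. Let $\mu$ be the probability measure on it that divides mass equally among children.

For $\lambda$ in this Cantor set, let $R_n(\lambda)$ be the number of rich nodes among its first $n$ ancestors. Then
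$$
\mu\big(B(\lambda,r_n)\big)\le(60\rho)^n\,B^{-R_n(\lambda)}.\tag{9}
$$
Since $N\geq24$, this gives $\mu(B(\lambda,r))=O(r^{3/4})$. Hence $\mu(\mathcal E)=0$.

Suppose $\lambda$ has a poor ancestor at a level with radius $r$. Then $\lambda$ is within $7\rho r$ of a good point of the corresponding walk. So $K$ is $2\beta$-straight at $(\lambda,2^{-j}r)$ for each straight scale $j$ of that point with $12\rho\le\beta2^{-j}$. There are at least $(1-2\eta)N$ such $j\in\{1,\dots,N\}$.

If $\liminf R_n(\lambda)/n<\eta$, the straight scales of $\lambda$ therefore have upper density at least $(1-\eta)(1-2\eta)>1-3\eta$, and $\lambda\in\mathcal E$. Thus $\liminf R_n(\lambda)/n\ge\eta$ for $\mu$-almost every $\lambda$. By (9), at these points
$$
\liminf_{r\to0}\frac{\log\mu(B(\lambda,r))}{\log r}\ \ge\ 1+\frac{\eta\log_2B-\log_260}{N}\ =\ 1+\frac1N .
$$
The mass distribution principle gives $\dim_HK\ge1+1/N>1$.

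Finally, let $V$ be an open set meeting $\partial M\setminus\mathbb R$. Take a closed disk in $V\cap(\mathbb D\setminus\mathbb R)$ centered at a boundary point. Its interior contains points outside $M$. It also contains interior points of $M$, since these are dense in $M\setminus\mathbb R$ [CKW, E2, K]. So $\partial M$ separates the open disk. A compact totally disconnected set cannot separate a plane domain. Hence $\partial M\cap V$ contains a nontrivial continuum off the real axis, and $\dim_H(\partial M\cap V)>1$.

Together with §6, this proves Theorem C. ∎
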